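# Kodaira vanishing and lifts to the sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract. —** Deligne, Illusie and Raynaud proved Kodaira vanishing for smooth projective varieties in characteristic $p$ that lift modulo $p^2$ and have dimension at most $p$. We show that the bound on the dimension cannot be dropped, even for varieties that lift to $\mathbb Z$. For every prime $p$ we give a smooth Fano scheme over $\mathbb Z$ on whose fibre at $p$ Kodaira vanishing fails. For $p=2$ it is the Hilbert scheme of two points in $\mathbb P^4$.

We also show that the bound can be dropped if the structure sheaf has an $\mathbb E_2$-lift to the sphere spectrum or to $\mathrm{MU}$. As applications, we obtain smooth projective $\mathbb Z_p$-schemes with torsion-free crystalline cohomology and a non-degenerate Hodge-to-de Rham spectral sequence modulo $p$, and others whose derived categories have no spherical lift.

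**Contents.** §1. Introduction · §2. The even filtration in characteristic $p$ · §3. Vanishing from $\mathbb E_2$-lifts · §4. Counterexamples over $\mathbb Z$ · §5. Cyclic covers

## §1. Introduction

Bökstedt's class $u\in\pi_2\mathrm{THH}(\mathbb F_p)$ generates a polynomial ring, but its image in Hochschild homology over $\mathbb Z$ satisfies $u^p=0$. The same $p$ bounds the dimension in the theorem of Deligne and Illusie. We'll show that ample line bundles detect the difference between the two base rings.

### §1.1. Kodaira vanishing beyond dimension $p$

Kodaira's vanishing theorem is false in characteristic $p$ [Ray]. The standard remedy is to assume that the variety lifts.

**1.1. Theorem** (Deligne–Illusie–Raynaud [DI, Corollaire 2.8]). *Let $X$ be smooth and projective of pure dimension $d$ over $\mathbb F_p$, and let $L$ be an ample line bundle. If $X$ lifts to $\mathbb Z/p^2$, then*
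$$H^j(X,\Omega^i_X\otimes L^{-1})=0\qquad\text{for } i+j<\min(d,p).$$

For $d\leqslant p$ this is the full Kodaira–Akizuki–Nakano theorem. For $d>p$ it leaves a question which, to our knowledge, has remained open.

**1.2. Question.** *Does the vanishing hold for all $i+j<d$? Does it at least hold for $i=0$ when $X$ and $L$ lift to $\mathbb Z_p$?*

We show that the answer depends on how far $X$ lifts. A lift to $\mathbb Z$ is not enough.

**1.3. Theorem** (see Theorem 4.2). *For every prime $p$ there is a smooth projective Fano scheme $X$ over $\mathbb Z$, of relative dimension $d=p(p+2)$, with a very ample line bundle $A$ such that*
$$H^{d-1}\bigl(X_{\mathbb F_p},A^{-1}\bigr)\neq 0 .$$
*For $p=2$ one can take $X=\operatorname{Hilb}^2(\mathbb P^4)$.*

A lift to the sphere is enough, and so is a lift to complex bordism.

**1.4. Theorem** (see Corollary 3.5). *Let $X$ be a smooth $\mathbb F_p$-scheme whose structure sheaf has an $\mathbb E_2$-lift over $\mathbb S$ or over $\mathrm{MU}$. Then $F_*\Omega^\bullet_X\simeq\bigoplus_i\Sigma^{-i}\Omega^i_X$. If $X$ is projective of pure dimension $d$ and $L$ is ample, then $H^j(X,\Omega^i_X\otimes L^{-1})=0$ for all $i+j<d$.*

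In particular, the Fano varieties of Theorem 1.3 have no such lift. We first explain where the ideas come from.

**1.5. Relation to work of Wagner.** Theorem 1.4 uses the main idea of [Wag]. An $\mathbb E_2$-lift of a ring $R$ splits topological Hochschild homology into a factor coming from the lift and a factor coming from the coefficients. This splitting respects only an $\mathbb E_1$-structure. That suffices for Pstrągowski's version [Pst] of the even filtration of Hahn–Raksit–Wilson [HRW], so the splitting passes to cohomology of de Rham type. Wagner takes coefficients in $\mathrm{ku}$ and obtains a $q$-Hodge filtration. We take coefficients in $\mathbb F_p$ and obtain a splitting of the conjugate filtration. The proof of Theorem 1.3, by contrast, is elementary and uses no homotopy theory.

**1.6. Relation to work of Petrov.** Deligne and Illusie asked whether the de Rham complex of a liftable variety decomposes in every dimension. Petrov [Pet1] showed that it doesn't: he constructed liftable varieties of dimension $p+1$ with non-degenerate Hodge-to-de Rham spectral sequence. This removes the known proof of vanishing, but doesn't contradict its conclusion. Theorem 1.3 does, and so it also gives Fano examples over $\mathbb Z$ of non-decomposability. The difference between divided and symmetric powers drives both his examples and ours. In [Pet2] he proves decomposability in all dimensions under a different hypothesis, quasi-$F$-splitting.

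**1.7. Relation to work of Lauritzen–Rao and Totaro.** The counterexamples to Kodaira vanishing in [LR] and [Tot] include Fano varieties. They are projectivised Frobenius pullbacks of homogeneous bundles, a construction specific to characteristic $p$. We replace the Frobenius pullback of a rank two bundle $W$ by the divided power $\Gamma^pW$. This is defined over $\mathbb Z$, and modulo $p$ it has $F^*W$ as a quotient. Our variety therefore contains one of their type, namely $\mathbb P(F^*W)$.

**1.8. Are the dimensions optimal?** By Theorem 1.1, any counterexample has dimension greater than $p$. We don't determine the smallest dimension in which one exists, and we don't expect it to be $p(p+2)$.

### §1.2. Degeneration and lifts of categories

Cyclic covers of our Fano schemes give two further results.

**1.9. Theorem** (see Theorem 5.1). *For every prime $p$ there are smooth projective $\mathbb Z_p$-schemes $Z$ and $Z'$ with the following properties.*

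(a) *The crystalline cohomology of $Z_{\mathbb F_p}$ is torsion-free, but its Hodge-to-de Rham spectral sequence doesn't degenerate.*

(b) *The spectral sequence from Hochschild homology to periodic cyclic homology of $Z'_{\mathbb F_p}$ doesn't degenerate. The category $\operatorname{Perf}(Z'_{\mathbb F_p})$ lifts neither to $\mathbb S$ nor to $\mathrm{MU}$.*

**1.10. Relation to work of Kaledin, Mathew and Devalapurkar.** The use of spherical lifts to prove degeneration goes back to Kontsevich and Kaledin [Kal]. Mathew [Mat] formulated it in terms of the Bökstedt class, and part (b) relies on his criterion. Devalapurkar [Dev] proved degeneration for schemes whose category lifts to $\mathrm{BP}\langle n-1\rangle$, assuming that the dimension is less than $p^n$ and that the Hochschild–Kostant–Rosenberg spectral sequence degenerates. Theorem 1.4 asks for an $\mathbb E_2$-lift instead, and decomposes the complex itself, as a vanishing theorem requires.

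Szafarczyk [Sza] obstructs $\mathbb E_\infty$-lifts of schemes. Part (b) obstructs lifts of the category alone. In the other direction, such lifts exist under finiteness hypotheses once enough primes are inverted [Rez, Theorem 9.1].

### §1.3. Organisation of this paper

In §2 we compute the even filtration on $\mathrm{THH}$ of a smooth algebra, with coefficients. In §3 we deduce Theorem 1.4. Theorem 1.3 is proved in §4, whose proof can be read on its own. Theorem 1.9 is proved in §5.

**1.11. Notation and conventions.**

(a) **Spectra.** A spectrum is *even* if its odd homotopy groups vanish. We write $\Sigma$ for the shift, also in derived categories.

(b) **De Rham complexes.** We write $F$ for the absolute Frobenius. For $X$ smooth over $\mathbb F_p$, the complex $F_*\Omega_X^\bullet$ is $\mathcal O_X$-linear, and the Cartier isomorphism identifies its cohomology sheaves with the $\Omega^i_X$. A complex is *decomposable* if it is equivalent to the sum of its shifted cohomology sheaves.

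(c) **Vector bundles.** We put $\mathbb P(V)=\operatorname{Proj}\operatorname{Sym}V$ and $\Gamma^nV=(\operatorname{Sym}^nV^\vee)^\vee$.

## §2. The even filtration in characteristic $p$

In this section we'll describe the conjugate filtration on de Rham cohomology in a way that is functorial for maps of $\mathbb E_1$-rings. We begin with the results that we take from the literature.

**2.1. The perfect even filtration.** We need three facts from [Pst].

(a) The associated graded of the perfect even filtration is a functor $B\mapsto\operatorname{gr}^*_{\mathrm{ev}}B$ from $\mathbb E_1$-rings to graded $\mathbb E_1$-rings [Pst, §3].

(b) If $B$ is even, then $\operatorname{gr}^n_{\mathrm{ev}}B\simeq\Sigma^{2n}\pi_{2n}B$ [Pst, Lemma 2.36].

(c) Let $B\to B^0$ be a map of $\mathbb E_\infty$-rings with $B^0$ even, and let $B^\bullet$ be its Čech nerve. Suppose that $M\otimes_BB^0$ and $M\otimes_B\operatorname{cofib}(B\to B^0)$ are even for every even $B$-module $M$. Then all $B^k$ are even, and $\operatorname{gr}^*_{\mathrm{ev}}B\to\lim_\Delta\operatorname{gr}^*_{\mathrm{ev}}B^\bullet$ is an equivalence [Pst, Theorem 6.26].

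**2.2. $\mathrm{THH}$ of $\mathbb F_p$-algebras.** Let $R$ be a smooth $\mathbb F_p$-algebra and let $R_{\mathrm{perf}}$ be its colimit along Frobenius. The map $R\to R_{\mathrm{perf}}$ is faithfully flat. The terms of its Čech nerve $R^\bullet$ are quasiregular semiperfect [BMS, §4, §8].

(a) We have $\pi_*\mathrm{THH}(\mathbb F_p)=\mathbb F_p[u]$ and $\pi_*\mathrm{THH}(R)\cong\Omega^*_R[u]$ [Hes, Theorem B]. In the colimit, $\pi_*\mathrm{THH}(R_{\mathrm{perf}})\cong R_{\mathrm{perf}}[u]$.

(b) Let $S$ be quasiregular semiperfect, and let $\operatorname{fil}_*(S)$ be the increasing conjugate filtration on its derived de Rham cohomology. Then $\mathrm{THH}(S)$ is even, and $\pi_{2*}\mathrm{THH}(S)\cong\operatorname{fil}_*(S)$ naturally as graded rings. The class $u$ acts by the inclusions $\operatorname{fil}_{n-1}(S)\subseteq\operatorname{fil}_n(S)$ [BMS, Theorems 7.1, 8.14 and 8.17]. In particular, $\pi_*\mathrm{THH}(S)$ is free over $\mathbb F_p[u]$.

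(c) By flat descent for exterior powers of the cotangent complex [BMS, Theorem 3.1], there are natural $R$-linear equivalences
$$\lim_\Delta\operatorname{fil}_n(R^\bullet)\simeq\tau^{\leqslant n}F_*\Omega_R^\bullet,\qquad \lim_\Delta\operatorname{fil}_n(R^\bullet)/\operatorname{fil}_{n-1}(R^\bullet)\simeq\Sigma^{-n}\Omega^n_R .$$

For an $\mathbb E_\infty$-algebra $T$ over $\mathrm{THH}(\mathbb F_p)$, put $\mathrm{THH}(R)_T=\mathrm{THH}(R)\otimes_{\mathrm{THH}(\mathbb F_p)}T$. For example, $\mathrm{THH}(R)_{\mathbb F_p}=\mathrm{HH}(R/\mathbb F_p)$.

**2.3. Proposition.** *Suppose that $T$ is connective and even, with $\pi_0T=\mathbb F_p$. Then $\operatorname{gr}^0_{\mathrm{ev}}\mathrm{THH}(R)_T\simeq R$, and there are $R$-linear equivalences*
$$\Sigma^{-2n}\operatorname{gr}^n_{\mathrm{ev}}\mathrm{THH}(R)_T\simeq\lim_\Delta\Bigl(\operatorname{fil}_*(R^\bullet)\otimes_{\mathbb F_p[u]}\pi_{2*}T\Bigr)_n ,$$
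*natural in $R$ and $T$. Here $(-)_n$ denotes the part of graded degree $n$.*

*Proof.* Put $B=\mathrm{THH}(R)_T$ and $B^0=\mathrm{THH}(R_{\mathrm{perf}})_T$. We check the hypothesis of 2.1(c). By 2.2(a),
$$\pi_*B\cong\Omega^*_R\otimes\pi_*T,\qquad\pi_*B^0\cong R_{\mathrm{perf}}\otimes\pi_*T .$$
The Koszul complex resolves $\pi_*B^0$ by the flat $\pi_*B$-modules $\pi_*B\otimes_R\Gamma^s(\Omega^1_R)\otimes_RR_{\mathrm{perf}}$, where $\Gamma^s(\Omega^1_R)$ has internal degree $s$.

Let $M$ be an even $B$-module. Then $\Omega^1_R$ acts by zero on $\pi_*M$. So the Künneth spectral sequence for $\pi_*(M\otimes_BB^0)$ has
$$E^2_{s,*}\cong\pi_*M\otimes_R\Gamma^s(\Omega^1_R)\otimes_RR_{\mathrm{perf}} .$$
This lies in even total degrees. Hence the spectral sequence collapses and $M\otimes_BB^0$ is even. The map $\pi_*M\to E^2_{0,*}$ is injective by faithful flatness. Thus $\pi_*M\to\pi_*(M\otimes_BB^0)$ is injective, and the cofibre is even as well.

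The Čech nerve of $B\to B^0$ is $\mathrm{THH}(R^\bullet)_T$. By the freeness in 2.2(b), its homotopy groups are $\operatorname{fil}_*(R^\bullet)\otimes_{\mathbb F_p[u]}\pi_{2*}T$. Now 2.1(b) and (c) give the formula, as an equivalence of graded $\mathbb E_1$-rings. In degree zero the limit is $\lim_\Delta R^\bullet\simeq R$. So the equivalence is $R$-linear in every degree. ∎

## §3. Vanishing from $\mathbb E_2$-lifts

We'll now prove Theorem 1.4. We allow a general base ring, so that the proof also shows where the bound in Theorem 1.1 comes from.

**3.1. Assumptions on $E$.** Let $E$ be a connective $\mathbb E_\infty$-ring with an $\mathbb E_\infty$-map $E\to\mathbb F_p$. We assume that $T=\mathrm{THH}(\mathbb F_p/E)$ is even. Note that $\pi_0T=\mathbb F_p$ and that $\mathrm{THH}(R/E)\simeq\mathrm{THH}(R)_T$.

**3.2. Definition.** An *$\mathbb E_2$-lift over $E$* of an $\mathbb F_p$-scheme $X$ is a presheaf $\widetilde{\mathcal O}$ of $\mathbb E_2$-$E$-algebras together with an equivalence $\widetilde{\mathcal O}\otimes_E\mathbb F_p\simeq\mathcal O_X$. The presheaf is defined on the affine opens subordinate to some open cover of $X$.

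A lift over $\mathbb S$ gives a lift over $\mathrm{MU}$ by base change.

**3.3. Theorem.** *Let $E$ be as in 3.1, and suppose that $u^n\neq0$ in $\pi_*T$. If a smooth $\mathbb F_p$-scheme $X$ has an $\mathbb E_2$-lift over $E$, then $\tau^{\leqslant n}F_*\Omega^\bullet_X$ is decomposable.*

*Proof.* The hypothesis on $u$ also holds for every smaller exponent. So it suffices to construct a section of the projection $\tau^{\leqslant n}F_*\Omega^\bullet_X\to\Sigma^{-n}\Omega^n_X$.

Let $U=\operatorname{Spec}R$ be an affine open on which the lift is defined, and put $M=\mathrm{THH}(\widetilde{\mathcal O}(U)/E)$. The functor $\mathrm{THH}(-/E)$ is symmetric monoidal. Hence $M$ is an $\mathbb E_1$-$E$-algebra, and we have equivalences of $\mathbb E_1$-rings
$$\mathrm{THH}(R)_T\simeq M\otimes_ET,\qquad\mathrm{THH}(R)_{\mathbb F_p}\simeq M\otimes_E\mathbb F_p .$$
The projection from the first ring to the second is induced by the augmentation $T\to\mathbb F_p$. The unit $\mathbb F_p\to T$ therefore induces a section
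$$s\colon\mathrm{THH}(R)_{\mathbb F_p}\longrightarrow\mathrm{THH}(R)_T$$
of this projection. It is a map of $\mathbb E_1$-rings, natural in $U$.

By 2.1(a) we can apply $\operatorname{gr}^*_{\mathrm{ev}}$ to $s$. In degree zero the projection is the identity of $R$, hence so is $\operatorname{gr}^0_{\mathrm{ev}}s$. Thus $\operatorname{gr}^n_{\mathrm{ev}}s$ is $R$-linear. By Proposition 2.3 and 2.2(c), it is a map
$$\Sigma^{-n}\Omega^n_R\longrightarrow\lim_\Delta\Bigl(\operatorname{fil}_*(R^\bullet)\otimes_{\mathbb F_p[u]}\pi_{2*}T\Bigr)_n \tag{1}$$
which is a section of the map induced by the augmentation $\pi_{2*}T\to\mathbb F_p$.

It remains to remove the coefficients. Choose a linear form $\lambda\colon\pi_{2n}T\to\mathbb F_p$ with $\lambda(u^n)=1$. Define
$$\rho\colon\pi_{2*}T\to\mathbb F_p[u]/u^{n+1},\qquad\rho(x)=\lambda(u^{n-j}x)\,u^j\quad\text{for }x\in\pi_{2j}T,\ j\leqslant n,$$
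and let $\rho$ be zero in higher degrees. This map is graded and $\mathbb F_p[u]$-linear, and modulo $u$ it is the augmentation.

Since $\operatorname{fil}_{-1}=0$, the degree $n$ part of $\operatorname{fil}_*(R^\bullet)/u^{n+1}$ is $\operatorname{fil}_n(R^\bullet)$. So $\mathrm{id}\otimes\rho$ maps the target of (1) to $\tau^{\leqslant n}F_*\Omega^\bullet_R$. This map is $R$-linear and commutes with the projections to $\Sigma^{-n}\Omega^n_R$. Composing it with (1) gives a section that is natural in $U$. By Zariski descent, these sections define a section over $X$. ∎

For $E=\mathbb Z$, the ring $\pi_*T$ is the divided power algebra on $u$, so Theorem 3.3 applies exactly when $n<p$. This is the range of [DI]. Over the other two base rings there is no bound.

**3.4. Lemma.** *For $E=\mathbb S$ or $E=\mathrm{MU}$, the ring $T$ is even, and $\pi_*T$ is a free $\mathbb F_p[u]$-module with a basis containing $1$.*

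*Proof.* For $\mathbb S$ this is Bökstedt's theorem. For $\mathrm{MU}$ we have
$$T/u\simeq\mathrm{MU}\otimes_{\mathrm{THH}(\mathrm{MU})}\mathbb F_p\simeq\mathbb F_p\otimes_C\mathbb F_p,\qquad C=\mathbb F_p\otimes_{\mathrm{MU}}\mathrm{THH}(\mathrm{MU}).$$
The ring $\pi_*\mathrm{THH}(\mathrm{MU})\cong\mathrm{MU}_*(SU)$ is exterior over $\mathrm{MU}_*$ on generators of odd degree [BCS]. So $\pi_*C$ is exterior over $\mathbb F_p$ on such generators, and the Künneth spectral sequence shows that $T/u$ is even.

It follows that multiplication by $u$ is surjective on the odd homotopy groups of $T$ and injective on the even ones. As $T$ is connective, the odd groups vanish. Finally, a bounded below, torsion-free graded $\mathbb F_p[u]$-module is free on any homogeneous lift of a basis modulo $u$. ∎

**3.5. Corollary.** *Let $X$ be a smooth $\mathbb F_p$-scheme with an $\mathbb E_2$-lift over $\mathbb S$ or $\mathrm{MU}$. Then $F_*\Omega^\bullet_X$ is decomposable. If $X$ is projective of pure dimension $d$ and $L$ is ample, then $H^j(X,\Omega^i_X\otimes L^{-1})=0$ for $i+j<d$.*

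*Proof.* The first claim follows from Theorem 3.3 and Lemma 3.4. The second follows from the first by Raynaud's argument [DI, Lemme 2.9], which we recall.

For a line bundle $N$, the terms of the complex $F_*\Omega^\bullet_X\otimes N$ are the sheaves $F_*(\Omega^i_X\otimes N^p)$. Decomposability therefore gives
$$\sum_{i+j=k}h^j(\Omega^i_X\otimes N)=\dim H^k(X,F_*\Omega^\bullet_X\otimes N)\leqslant\sum_{i+j=k}h^j(\Omega^i_X\otimes N^p).$$
Start with $N=L^{-1}$ and iterate. For $k<d$ the right-hand side eventually vanishes, by Serre vanishing and duality. ∎

**3.6. Examples.** Smooth toric varieties lift to $\mathbb S$, by means of monoid algebras.

Every smooth projective curve has an $\mathbb E_2$-lift over $\mathrm{MU}$, although in genus at least two its Frobenius doesn't lift. Indeed, lift the curve to $\mathbb Z_p$. Cover its special fibre by two affine opens $U_1,U_2$ of the lift, with étale coordinates $y_1,y_2$. By [HA, Theorem 7.5.0.6], each $U_i$ lifts to an étale extension of $\mathbb S_p[y_i]$. Restrict these lifts to $U_1\cap U_2$ and tensor with $\mathrm{MU}$, obtaining even rings $B_1$ and $B_2$.

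Since $\mathbb S[y_1]$ has an $\mathbb E_2$-cell structure with even cells [Wag, Lemma B.1], the element $y_1\in\pi_0B_2$ comes from an $\mathbb E_2$-map $\mathbb S[y_1]\to B_2$. The induced map $\mathrm{MU}\otimes\mathbb S_p[y_1]\to B_2$ is étale, so it extends to an equivalence of $\mathbb E_2$-rings $B_1\simeq B_2$. Restricting this to the spherical lift and extending scalars again makes it $\mathrm{MU}$-linear. Two charts can be glued without a cocycle condition.

## §4. Counterexamples over $\mathbb Z$

In this section we'll prove Theorem 1.3. The plan is to find an adjoint line bundle that has no sections in characteristic zero but acquires one in characteristic $p$.

**4.1. Divisors on lines.** Fix an integer $n\geqslant2$, put $c=n(n+1)/2$, and fix $N\geqslant c+2$. Let $G$ be the Grassmannian over $\mathbb Z$ of rank two quotients $\mathcal O^N\twoheadrightarrow W$, and put $H=\det W$. Define
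$$X_{n,N}=\mathbb P(\Gamma^nW)\xrightarrow{\ \pi\ }G .$$
This scheme is smooth and projective over $\mathbb Z$, of relative dimension $d=2(N-2)+n$. We write $D$ for its tautological line bundle, so that $\pi_*D=\Gamma^nW$, and we write $H$ also for $\pi^*H$.

We have $(\Gamma^nW)^\vee\cong\operatorname{Sym}^nW\otimes H^{-n}$. So a point of $X_{n,N}$ is a line in $\mathbb P^{N-1}$ together with an effective divisor of degree $n$ on it.

**4.2. Theorem.** *The scheme $X=X_{n,N}$ is Fano, and $A=D^{n+2}\otimes H^{N-c-1}$ is very ample. For every prime $p$ dividing $n$,*
$$H^1\bigl(X_{\mathbb F_p},\omega_X\otimes A\bigr)\neq0\qquad\text{and}\qquad H^{d-1}\bigl(X_{\mathbb F_p},A^{-1}\bigr)\neq0 .$$

Taking $n=p$ and $N=c+2$ gives $d=p(p+2)$, as in Theorem 1.3. Other values of $n$ give a single scheme on which vanishing fails at any prescribed finite set of primes. The proof needs three lemmas.

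**4.3. Lemma.** *For $a,b\geqslant1$, the line bundle $D^a\otimes H^b$ is very ample. Moreover, $\omega_X\cong D^{-n-1}\otimes H^{c-N}$.*

*Proof.* The surjection $\Gamma^n(\mathcal O^N)\twoheadrightarrow\Gamma^nW$ embeds $X$ into $G\times\mathbb P(\Gamma^n\mathbb Z^N)$. Under this embedding, $H$ and $D$ are the restrictions of the Plücker bundle and of $\mathcal O(1)$. This proves the first claim.

The bundle $\Gamma^nW$ has rank $n+1$ and determinant $H^c$, and $\omega_G\cong H^{-N}$. The second claim is then the formula for the canonical bundle of a projective bundle. ∎

**4.4. Lemma.** *We have $H^0(G_{\mathbb Q},\Gamma^nW\otimes H^{-1})=0$.*

*Proof.* Over $\mathbb Q$ we have $\Gamma^nW\cong\operatorname{Sym}^nW$. So the group in question is the space of sections of $\mathcal O(n)\otimes H^{-1}$ on the flag variety $\mathbb P(W)$.

The fibres of $\mathbb P(W)\to\mathbb P^{N-1}$ are projective spaces of dimension $N-2\geqslant1$. On each of them, $\mathcal O(n)$ is trivial and $H$ has degree one. Hence every section vanishes on every fibre. ∎

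**4.5. Lemma.** *If $p$ divides $n$, then $H^0(G_{\mathbb F_p},\Gamma^nW\otimes H^{-1})\neq0$.*

*Proof.* Let $S=W^\vee$, and consider the exact Koszul sequence
$$0\to\operatorname{Sym}^{n-2}S\otimes\Lambda^2S\to\operatorname{Sym}^{n-1}S\otimes S\xrightarrow{\ \kappa\ }\operatorname{Sym}^nS\to0 .$$
The de Rham differential $\mathrm d\colon\operatorname{Sym}^nS\to\operatorname{Sym}^{n-1}S\otimes S$ is $\mathcal O_G$-linear, and $\kappa\circ\mathrm d=n$ by Euler's identity. Modulo $p$ it therefore factors through a map
$$\operatorname{Sym}^nS\longrightarrow\operatorname{Sym}^{n-2}S\otimes\Lambda^2S .$$
This map is nonzero: in a local basis $x,y$ of $S$ we have
$$\mathrm d(x^{n-1}y)=x^{n-2}(x\,\mathrm dy-y\,\mathrm dx)\pmod p .$$

Dualising and twisting by $H^{-1}$ gives a nonzero map $\Gamma^{n-2}W\to\Gamma^nW\otimes H^{-1}$ on $G_{\mathbb F_p}$. Its source is a quotient of $\Gamma^{n-2}(\mathcal O^N)$, hence globally generated. So some global section has nonzero image. ∎

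*Proof of Theorem 4.2.* Lemma 4.3 shows that $\omega_X^{-1}$ and $A$ are very ample. It also shows that
$$\delta:=\omega_X\otimes A\cong D\otimes H^{-1}.$$
Thus $H^i(X,\delta)=H^i(G,\Gamma^nW\otimes H^{-1})$, and the same holds over any base ring.

The group $H^0(X,\delta)$ is torsion-free, so it vanishes by Lemma 4.4. The long exact sequence for multiplication by $p$ then identifies $H^0(X_{\mathbb F_p},\delta)$ with the $p$-torsion subgroup of $H^1(X,\delta)$. By Lemma 4.5 this subgroup is nonzero. Since $H^1(X,\delta)$ is finitely generated, $H^1(X,\delta)/p$ is nonzero too, and it injects into $H^1(X_{\mathbb F_p},\delta)$. The last assertion follows by Serre duality. ∎

**4.6. Example.** A subscheme of length two spans a unique line, so $X_{2,5}=\operatorname{Hilb}^2(\mathbb P^4)$. Here $\omega_X=D^{-3}\otimes H^{-2}$ and $A=D^4\otimes H$. The discriminant $\beta^2-4\alpha\gamma$ of a binary form $\alpha x^2+\beta xy+\gamma y^2$ is a section of $\delta^2$. Modulo $2$ it has a square root $\beta$, and this is the section from Lemma 4.5.

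**4.7. Corollary.** *If $p$ divides $n$, then the de Rham complex of $(X_{n,N})_{\mathbb F_p}$ is not decomposable, and this variety has no $\mathbb E_2$-lift over $\mathbb S$ or $\mathrm{MU}$.*

*Proof.* By the proof of Corollary 3.5, either property would contradict Theorem 4.2. ∎

## §5. Cyclic covers

In this section we'll prove Theorem 1.9, by running the cyclic cover argument of Esnault–Viehweg [EV] backwards. A subscript $0$ denotes the special fibre of a $\mathbb Z_p$-scheme.

**5.1. Theorem.** *For every prime $p$ there are smooth projective $\mathbb Z_p$-schemes $Z$ and $Z'$ with the following properties.*

(a) *The groups $H^*_{\mathrm{crys}}(Z_0/\mathbb Z_p)$ are torsion-free, and the Hodge-to-de Rham spectral sequence of $Z_0$ doesn't degenerate.*

(b) *The spectral sequence $\mathrm{HH}_*(Z'_0/\mathbb F_p)[t^{\pm1}]\Rightarrow\mathrm{HP}_*(Z'_0/\mathbb F_p)$ doesn't degenerate. For $E=\mathbb S$ or $\mathrm{MU}$, there is no small $E$-linear stable $\infty$-category $\mathcal C$ with an $\mathbb F_p$-linear equivalence $\mathcal C\otimes_E\mathbb F_p\simeq\operatorname{Perf}(Z'_0)$.*

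**5.2. The covers.** Let $X$ be the base change of $X_{p,N}$ to $\mathbb Z_p$, and let $L$ be a positive power of $A$. Call an integer $e\geqslant1$ *good for $L$* if
$$H^a(X_0,\Omega^b\otimes L^{-e})=0\qquad\text{for all }a+b<d .$$
By Serre vanishing and duality, there is an $e_0$ such that every $e\geqslant e_0$ is good.

By Poonen's Bertini theorem [Poo, Theorem 1.1], for all large $m$ the bundle $L^m$ has a section whose zero scheme $Y$ is smooth over $\mathbb Z_p$. Choose such an $m$ with
$$m\equiv-1\pmod p,\qquad e_0\leqslant e':=(m+1)/p<m .$$
Let $Z(L)\to X$ be the $\mu_m$-cover obtained by extracting an $m$-th root of this section. It is smooth and projective over $\mathbb Z_p$.

The $\mu_m$-action grades the de Rham complex of $Z(L)$ by $\mathbb Z/m$. After pushing forward to $X$, the $b$-forms of weight $0$ are $\Omega^b_X$. For $0<e<m$, the $b$-forms of weight $e$ are $\Omega^b_X(\log Y)\otimes L^{-e}$ [EV, Lemma 3.16].

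**5.3. Lemma.** *For $e\geqslant e_0$ and $a+b<d$, we have $H^a(X_0,\Omega^b(\log Y_0)\otimes L^{-e})=0$.*

*Proof.* Both $e$ and $e+m$ are good. So the restriction sequence gives $H^a(Y_0,\Omega^b_{X_0}|_{Y_0}\otimes L^{-e})=0$ for $a+b<d-1$. Now consider the conormal sequence
$$0\to\Omega^{b-1}_{Y_0}\otimes L^{-m}\to\Omega^b_{X_0}|_{Y_0}\to\Omega^b_{Y_0}\to0 .$$
By induction on $b$, for all $e\geqslant e_0$ at once, it gives $H^a(Y_0,\Omega^b_{Y_0}\otimes L^{-e})=0$ for $a+b<d-1$. The lemma then follows from the residue sequence
$$0\to\Omega^b_{X_0}\to\Omega^b_{X_0}(\log Y_0)\to\Omega^{b-1}_{Y_0}\to0 .\qquad∎$$

**5.4. Lemma.** *If $e=1$ or $e_0\leqslant e<m$, then the weight $e$ part of $H^k_{\mathrm{dR}}(Z(L)_0)$ vanishes for $k<d$. The weight $1$ part is concentrated in degree $d$.*

*Proof.* For $e_0\leqslant e<m$, apply Lemma 5.3 to the Hodge-to-de Rham spectral sequence.

For $e=1$ we use the conjugate spectral sequence instead. The inverse Cartier operator multiplies weights by $p$, and $pe'\equiv1\pmod m$. So the weight $1$ part of de Rham cohomology is computed from the weight $e'$ part of Hodge cohomology. By Lemma 5.3, this vanishes in total degree less than $d$.

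Finally, Poincaré duality pairs weight $1$ in degree $k$ with weight $m-1$ in degree $2d-k$. Since $m-1\geqslant e_0$, the weight $1$ part also vanishes for $k>d$. ∎

*Proof of Theorem 5.1.* (a) By Theorem 4.2, the integer $1$ is not good for $A$. Let $r$ be the largest integer that is not good for $A$, and put $L=A^r$. Then $1$ is not good for $L$, and we can take $e_0=2$. Let $Z=Z(L)$.

By Lemma 5.4 and Poincaré duality, the de Rham cohomology of $Z_0$ in nonzero weights is concentrated in degree $d$. So the nonzero weights of $R\Gamma_{\mathrm{dR}}(Z/\mathbb Z_p)$ form a perfect complex whose reduction modulo $p$ lies in a single degree. Its cohomology is therefore free. The weight $0$ part is the de Rham cohomology of $X$, which is free because $X$ is a projective bundle over a Grassmannian. Hence $H^*_{\mathrm{crys}}(Z_0/\mathbb Z_p)=H^*_{\mathrm{dR}}(Z/\mathbb Z_p)$ is torsion-free.

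Now choose $a,b$ with $H^a(X_0,\Omega^b\otimes L^{-1})\neq0$ and with $a+b$ minimal. Then $a+b<d$. Tensor the sequence
$$0\to\Omega^{b-1}_{X_0}(\log Y_0)\otimes L^{-m}\to\Omega^{b-1}_{X_0}\to\Omega^{b-1}_{Y_0}\to0$$
with $L^{-1}$. Minimality and Lemma 5.3 give $H^{a-1}(Y_0,\Omega^{b-1}_{Y_0}\otimes L^{-1})=0$. By the residue sequence, it follows that $H^a(X_0,\Omega^b(\log Y_0)\otimes L^{-1})\neq0$.

So $Z_0$ has nonzero Hodge cohomology of weight $1$ in total degree $a+b<d$. By Lemma 5.4, it has no de Rham cohomology of that weight and degree. Hence the spectral sequence doesn't degenerate.

(b) Put $Z'=Z(A)$. To test degeneration we may extend scalars to $\overline{\mathbb F}_p$. There $\mu_m$ is a constant group of order prime to $p$, so the spectral sequence splits according to weights.

The structure sheaf is a retract of the Hochschild homology sheaf. So the weight $1$ part of $\mathrm{HH}_{1-d}(Z_0')$ contains $H^{d-1}(X_0,A^{-1})$, which is nonzero. On the other hand, $\mathrm{HP}(Z'_0)$ has a natural complete and exhaustive filtration whose graded pieces are the even shifts of $R\Gamma_{\mathrm{dR}}(Z_0')$ [BMS, Theorem 1.17]. By Lemma 5.4, its weight $1$ part lies in degrees congruent to $d$ modulo $2$. Hence the spectral sequence doesn't degenerate.

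Suppose now that $\mathcal C$ exists, and put $T=\mathrm{THH}(\mathbb F_p/E)$. Symmetric monoidality gives equivalences of $T$-modules
$$\mathrm{THH}(Z'_0)\otimes_{\mathrm{THH}(\mathbb F_p)}T\simeq\mathrm{THH}(\mathcal C/E)\otimes_ET\simeq\mathrm{HH}(Z_0'/\mathbb F_p)\otimes_{\mathbb F_p}T .$$
By Lemma 3.4, the homotopy groups on the right have no $u$-torsion. By the same lemma, those on the left contain $\pi_*\mathrm{THH}(Z_0')$ as a direct summand. So $\pi_*\mathrm{THH}(Z'_0)$ has no $u$-torsion.

Mathew [Mat, §4] shows that if a smooth and proper $\mathbb F_p$-linear category has $u$-torsion-free $\pi_*\mathrm{THH}$, then its spectral sequence from $\mathrm{HH}$ to $\mathrm{HP}$ degenerates. This contradicts what we have just proved. ∎
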